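\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\hM{\hat M}
\def\cC{\mathcal C}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\one{\mathbf 1}
\def\bh{\mathbf h}
\def\pA{pseudo-Anosov}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
\textbf{On virtual embeddings of \pA\ maps in toral automorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
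\end{center}

\begin{quote}
\noindent\textbf{Abstract:}
We show that every \pA\ map $\phi$ of a closed orientable surface has a lift to a finite unbranched cover which is conjugate to the restriction of a hyperbolic toral automorphism to an invariant, topologically embedded surface. Up to powers, the automorphism may be taken to be a product of copies of any prescribed hyperbolic automorphism. We also show that every algebraic unit which is not a root of unity is a homological eigenvalue of a lift of a power of $\phi$. Both results come from a two-complex, built from cut-open covers of the surface, on which a chosen integer matrix is carried out one elementary move at a time. A ping-pong argument embeds its fundamental group in that of the mapping torus, and theorems of Agol and Wise supply the covers.
\end{quote}

\tableofcontents

\section{Introduction}

Pseudo-Anosov maps are usually introduced as the higher genus relatives of hyperbolic toral automorphisms. Sometimes the relation is closer than an analogy. When the action of a \pA\ map $\phi$ on first homology has a hyperbolic integer matrix as a quotient, a theorem of Franks \cite{franks} gives a semiconjugacy from $\phi$ into the corresponding automorphism of a torus. Fathi \cite{fathi} used this to produce invariant sets which are finite-to-one images of surfaces. In his study of the eigen-structures of \pA\ maps, Boyland \cite{boyland} singles out the question of whether such a semiconjugacy can be injective. This is the first case of a question of Smale, who asked whether a hyperbolic toral automorphism can have a compact invariant manifold other than a finite union of tori (see \cite{band,hirsch}).

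For a given $\phi$ there are two obstacles. The homology may have no hyperbolic part, and in that case every semiconjugacy is constant. When there is a hyperbolic part, the semiconjugacy may still identify points. Our main result, Theorem~\ref{embed}, is that both obstacles always disappear in a finite cover: \emph{every \pA\ map of a closed orientable surface lifts to a finite unbranched cover on which it embeds in a hyperbolic toral automorphism}. There is no hypothesis on the foliations, the dilation or the action on homology. In particular Smale's question has a positive answer, and the examples include a lift of every such map.

The linear map can also be prescribed. After passing to powers it may be taken to be a product of cat maps, and by Corollary~\ref{factor} a lift of a power of $\phi$ has the cat map itself as a factor. Behind this is a statement about the homological spectrum. Theorem~\ref{spectrum} says that \emph{every algebraic unit which is not a root of unity is an eigenvalue on first homology of a lift of some power of $\phi$}. Homological eigenvalues are always units. So, once covers and powers are allowed, the spectrum away from the roots of unity is as large as it could be, and it is the same for all \pA\ maps.

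The construction begins in \S\ref{blocksec}, where we cut suitable covers of the surface along two or three curves. We call the results blocks. In \S\ref{treesec} blocks are labelled by vectors and glued in pairs and triples. At a triple gluing one label is a signed sum of the other two, and so a sequence of gluings performs any desired change of basis of $\Z^d$. The difficulty is that three surfaces attached to one curve must overlap in the universal cover. The blocks are designed so that they nevertheless leave the curve in disjoint sets of directions, and this gives a ping-pong argument. In \S\ref{specsec} the labels become a twisted two-cycle, which proves the result on the spectrum.

In \S\ref{semisec} the same labels give an explicit series for a semiconjugacy to a torus. It is close to zero except near the two-complex, so it can be used to locate a point. To locate a point uniquely we need a cover in which translates of the complex have no accidental common intersections. This is found in \S\ref{quotsec}, and the embedding theorem is proved in \S\ref{allsec}.

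We now describe the closest earlier work. Fathi's semiconjugacies are locally injective away from the singularities. Band \cite{band} found a class of maps for which local injectivity always fails at the singularities. Barge and Kwapisz \cite{bk} proved that a \pA\ map with orientable foliations and hyperbolic action on homology embeds almost everywhere. By a theorem of Ma\~n\'e \cite{mane} the invariant surfaces found here cannot be $C^1$, which agrees with the low regularity of eigen-cocycles established in \cite{boyland}.

On the homological side, Liu \cite{liu} proved McMullen's conjecture that some lift of $\phi$ has an eigenvalue off the unit circle, and Hadari \cite{hadari} did so independently for surfaces with boundary. A toral automorphism requires more, since all Galois conjugates of the eigenvalue must be off the circle. We do not use these results, and Theorem~\ref{spectrum} gives another proof of the closed \pA\ case. Like Liu's, it rests on the work of Agol \cite{agol} and Wise \cite{wise}.

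Several of our methods have precedents. Cooper, Long and Reid \cite{clr} and Masters \cite{masters} built surfaces in mapping tori by cutting and regluing covers of the fiber. Sun \cite{sun} prescribed virtual homological torsion by immersing a two-complex and applying subgroup separability, and that is the model for \S\ref{specsec}. The series in \S\ref{semisec} is a form of the summation formula of Franks and Shub \cite{franks,shub}, as presented in \cite{boyland}. The argument of \S\ref{quotsec} combines the height reduction of Agol, Groves and Manning \cite{agm,agol} with a shortening argument of Groves and Manning \cite{gm}.

\section{Preliminaries}

\subsection{Lifts and the circle at infinity}

Throughout, $M$ is a closed oriented surface of genus at least two, and $\phi$ is an orientation-preserving \pA\ map of $M$ with dilation $\lambda$. Finite covers are connected and unbranched. Let $\hM$ be the universal cover and $\Pi$ its deck group. Let $G$ be the group of all lifts to $\hM$ of all powers of $\phi$. Write $\psi(g)=n$ when $g$ covers $\phi^n$, and put $G_k=\psi^{-1}(k\Z)$.

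The group $G$ is the fundamental group of the mapping torus $N$ of $\phi$. If $G'<G$ has finite index and $\psi(G')=k\Z$, then an element of $G'$ with $\psi=k$ induces a lift of $\phi^k$ to $\hM/(G'\cap\Pi)$. The mapping torus of this lift is the cover of $N$ with group $G'$.

Fix a hyperbolic metric on $M$. Metric notions refer to it unless they are called flat. The group $G$ acts on the circle at infinity $S_\infty$. A \emph{stable leaf} is a leaf of the lifted stable geodesic lamination, and similarly for unstable leaves. A nonsingular point $p\in\hM$ lying over a periodic point determines one leaf of each kind, and we call these leaves \emph{periodic}. The following is standard \cite{cb,flp}.

\begin{fact}\label{leaves}
The statements below hold, and (a)--(c) also hold with stable and unstable exchanged.
\begin{enumerate}
\item An end of a stable leaf is not an end of an unstable leaf, and is not fixed by a nontrivial element of $\Pi$. A periodic leaf shares no end with another leaf, and it determines its point $p$.
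\item A point of $S_\infty$ which is not an end of a stable leaf has arbitrarily small neighborhoods which are intervals cut off by stable leaves.
\item The $\Pi$-translates of any stable leaf are dense in the lifted stable lamination. The projection of a half-leaf crosses every closed geodesic infinitely often.
\item For $p$ as above, some $g\in G$ with $\psi(g)>0$ fixes $p$ and has exactly four fixed points in $S_\infty$. The ends of the unstable leaf of $p$ are attracting, and those of its stable leaf are repelling.
\end{enumerate}
\end{fact}

\begin{definition}[Lines]
Fix an oriented, separating, simple closed geodesic in $M$. Let $\ell_0$ be a lift, and let $c$ generate its stabilizer in $\Pi$. A \emph{line} is a translate $g\ell_0$ with $g\in G$, by which we mean the oriented geodesic whose ends are the $g$-images of those of $\ell_0$. Its \emph{level} is $\psi(g)$.
\end{definition}

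Since $\phi$ has no periodic curves, the stabilizer in $G$ of the pair of ends of $\ell_0$ is $\langle c\rangle$. So the level is well defined, and $\Pi$ acts transitively on the lines of each level. Lines are axes of elements of $\Pi$, and hence distinct lines have no common end.

\subsection{Subgroups of $G$}

A subgroup is \emph{separable} if it is an intersection of subgroups of finite index. The \emph{height} of an infinite subgroup $H$ is the largest $r$ for which there are distinct cosets $g_1H,\dots,g_rH$ with $\bigcap g_iHg_i^{-1}$ infinite. Finite subgroups have height zero. We use ``virtually special'' in the compact sense of \cite{wise}; such groups are residually finite.

\begin{fact}\label{groups}\
\begin{enumerate}
\item The manifold $N$ is hyperbolic \cite{otal}. The group $G$ is torsion-free, word hyperbolic and virtually special, and its finitely generated subgroups are separable \cite{agol}. Finitely generated subgroups of $\Pi$ are separable in $\Pi$ \cite{scott78}.
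\item A finitely generated subgroup of $G$ is either quasiconvex or a virtual fiber group \cite{tame,cg,canary}. In the second case it has a finite index subgroup which is normal in a finite index subgroup of $G$.
\item A quasiconvex subgroup of a word hyperbolic group has finite height \cite{gmrs}.
\end{enumerate}
\end{fact}

\section{Blocks}\label{blocksec}

We will attach as many as three surfaces to a single line. Each gets one of the \emph{types} $-,0,+$, and each type is allotted its own set of directions at infinity. A surface is kept out of the other directions by placing further boundary lines across them. We first block these directions with leaves, and then replace the leaves by nearby lines of very high or very low level.

\subsection{Screens}

Let $S_0$ be $S_\infty$ minus the ends of $\ell_0$. The group $\langle c\rangle$ acts properly and cocompactly on $S_0$, and in this subsection ``invariant'' refers to this action. A leaf $\sigma$ which does not cross $\ell_0$ cuts off an open interval $V(\sigma)$ whose closure lies in $S_0$.

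Let $E^s$ be the set of points of $S_0$ which lie in no $V(\sigma)$ with $\sigma$ stable, and define $E^u$ in the same way. The set $E^s$ is invariant and closed in $S_0$. It contains both ends of every stable leaf which crosses $\ell_0$. By Fact~\ref{leaves}(b) it consists of ends of stable leaves. Thus $E^s$ and $E^u$ are disjoint, and each meets both components of $S_0$.

\begin{definition}[Screen]
A \emph{screen} is a finite family of periodic leaves $\sigma_i$, none crossing $\ell_0$, such that the intervals $c^jV(\sigma_i)$ have pairwise disjoint closures. It \emph{covers} a set which is contained in the union of these intervals.
\end{definition}

\begin{lemma}\label{screens}
There are disjoint invariant open sets $X_-,X_0,X_+\subset S_0$, whose union is not dense, with $E^u\subset X_-$ and $E^s\subset X_+$. For each type $\tau$ there is a screen $\{\sigma_i\}_{i\in\cI_\tau}$ covering $S_0\setminus X_\tau$. The leaves indexed by $\cI_+$ are stable and those indexed by $\cI_-$ are unstable. The periodic points $p_i$ of all the leaves in the three screens lie in distinct $G$-orbits.
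\end{lemma}

\begin{proof}
Let $C\subset S_0$ be closed, invariant and disjoint from $E^s$. Each point of $C$ lies in some $V(\sigma)$ with $\sigma$ stable, and by Fact~\ref{leaves}(c) we may take $\sigma$ periodic. Finitely many $\langle c\rangle$-orbits of such intervals cover $C$. Any two of them are nested or have disjoint closures, so the maximal ones give a stable screen covering $C$. If $C$ contains no end of a stable leaf, then by Fact~\ref{leaves}(b) the closed intervals can be kept inside any given invariant neighborhood of $C$. The same holds with stable and unstable exchanged.

Using disjoint neighborhoods, cover $E^u$ by a stable screen and $E^s$ by an unstable one. Together these form the screen indexed by $\cI_0$. In each of its intervals $V(\sigma_i)$ choose a compact interval $J$ whose interior contains $(E^s\cup E^u)\cap V(\sigma_i)$, and a compact interval $J'$ whose interior contains $J$. Let $X_+$ be the union of the translates of the interiors of the $J$ for unstable $\sigma_i$. Define $X_-$ likewise using the stable $\sigma_i$. Let $X_0$ be the complement in $S_0$ of the translates of all the $J'$.

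The first paragraph now gives the screens for $S_0\setminus X_\pm$. Being a screen which covers a given closed invariant set is an open condition on the leaves. As $\phi$ has infinitely many periodic orbits, Fact~\ref{leaves}(c) lets us move the leaves slightly so that the $p_i$ lie in distinct orbits.
\end{proof}

Put $Y_\tau=S_\infty\setminus X_\tau$. This closed set contains the ends of $\ell_0$. When a line $\ell=g\ell_0$ has been given the type $\tau$, we write $X(\ell)=gX_\tau$ and $Y(\ell)=gY_\tau$.

\subsection{Construction of blocks}

Blocks come in two \emph{shapes}, both depending on an integer $m$. The \emph{short} shape uses the types $-,+$ with levels $n_-=0$ and $n_+=m$. The \emph{long} shape uses all three types, with $n_-=0$, $n_0=m$ and $n_+=2m$.

\begin{proposition}\label{block}
Given $R>0$ there is an $m>0$ such that the following holds for each shape. There are a finite index subgroup $\Gamma<\Pi$ and a family $\cL$ of pairwise disjoint lines, consisting of one $\Gamma$-orbit of level $n_\tau$ for each type $\tau$ of the shape, with these properties.
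\begin{enumerate}
\item The group $\Gamma$ contains the stabilizer of each line of $\cL$, and the image of $\bigcup\cL$ in $\hM/\Gamma$ has connected complement.
\item If distinct lines $\ell,\ell'$ bound the same component of $\hM\setminus\bigcup\cL$, then $Y(\ell)\cap Y(\ell')=\emptyset$.
\item Some component $F_*$ contains a closed ball $D$ of radius $R$ whose distance from the convex hull of $Y(\ell)$ exceeds $R$, for every boundary line $\ell$ of $F_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first replace the leaves of the screens by lines. For $i\in\cI_\tau$ put $\tau(i)=\tau$. Put $\tau'(i)=+$ if $\sigma_i$ is unstable and $\tau'(i)=-$ if it is stable. Let $g_i$ be the element given by Fact~\ref{leaves}(d) for $p_i$, or its inverse, chosen so that the ends of $\sigma_i$ attract. Then $\psi(g_i)$ has the same sign as $n_{\tau'(i)}-n_{\tau(i)}$.

The repelling points of $g_i$ are the ends $\eta_i\in V(\sigma_i)$ and $\eta_i'\notin\overline{V(\sigma_i)}$ of the other leaf through $p_i$. Our closed geodesic separates $M$, so that leaf crosses its lifts in both directions. Hence there is an $a_i\in\Pi$ with $\eta_i$ to the right and $\eta_i'$ to the left of $a_i\ell_0$.

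The points $\xi_i=a_i^{-1}\eta_i$ and $\xi_i'=a_i^{-1}\eta_i'$ are the ends of a periodic leaf crossing $\ell_0$. This leaf is stable when $\tau'(i)=+$ and unstable when $\tau'(i)=-$. So both points lie in $X_{\tau'(i)}$, and outside the closed intervals of the screen indexed by $\cI_{\tau'(i)}$. Since the $p_i$ are in distinct $G$-orbits, all the points $\xi_i,\xi_i'$ are in distinct $\langle c\rangle$-orbits. We may therefore choose open intervals $O_i\ni\xi_i$ and $O_i'\ni\xi_i'$ in $X_{\tau'(i)}$, and open intervals $U_i\supset\overline{V(\sigma_i)}$, so that:
\begin{itemize}
\item[(i)] the intervals $c^jO_i$ are pairwise disjoint;
\item[(ii)] for each $\tau$, the intervals $c^jU_i$ with $\tau(i)=\tau$, together with the $c^jO_i'$ with $\tau'(i)=\tau$, have pairwise disjoint closures contained in $S_0$.
\end{itemize}
The set $J_i=Y_{\tau(i)}\cap U_i$ is a compact subset of $V(\sigma_i)$.

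Let $m$ be a multiple of all the $\psi(g_i)$. Put $b_i=g_i^{e_i}a_i$, where $e_i>0$ is determined by $\psi(b_i)=n_{\tau'(i)}-n_{\tau(i)}$. The negative powers of $g_i$ converge to $\eta_i$ uniformly on $J_i$, and to $\eta_i'$ uniformly on $S_\infty\setminus U_i$. So for $m$ large,
\begin{equation}\label{guard}
J_i\subset b_iO_i\qquad\text{and}\qquad U_i\cup b_iO_i'=S_\infty .
\end{equation}
In particular $b_i\ell_0$ has its ends in $U_i$. It has $\ell_0$ on its left and $b_iO_i$ on its right.

Next we form a graph. Its vertices are the lines of the levels $n_\tau$, each given the corresponding type. For each $i$ and each $g$ with $\psi(g)=n_{\tau(i)}$ there is an edge from $g\ell_0$ to $gb_i\ell_0$, and we call the second line a \emph{guard} of the first. The \emph{ports} of this edge are $gU_i$ at $g\ell_0$ and $gb_iO_i'$ at the guard. By (ii), the ports at a vertex are disjoint and miss its ends. By \eqref{guard}, the two ports of an edge cover $S_\infty$.

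Along a path without backtracking, each forward port therefore contains the next forward port and the ends of the next line. So the first port contains the ends of all later lines. It follows that a component $\cC$ of the graph is a tree of pairwise disjoint lines. Moreover, if $\ell$ and $\ell'$ are adjacent in $\cC$, a third line of $\cC$ has its ends in a port containing no end of $\ell$ or $\ell'$. It therefore misses their common perpendicular.

The group $\Pi$ acts on the graph with a finite connected quotient, which has one vertex for each type. So the stabilizer $\Gamma_0$ of $\cC$ is finitely generated, has one orbit in $\cC$ for each type, and contains the stabilizer of each line of $\cC$. Let $\Sigma$ be the union of the lines of $\cC$ and the common perpendiculars of adjacent lines. Then $\Sigma/\Gamma_0$ is compact. The ports at a vertex miss an open interval, so $\Sigma$ misses a half-plane. Choose a closed ball $D^+$ disjoint from $\Sigma$, of a radius to be specified below.

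The elements $\gamma\in\Pi$ for which $\gamma\Sigma$ meets $\Sigma\cup D^+$ lie in finitely many double cosets of $\Gamma_0$. By separability there is a finite index subgroup $\Gamma\supset\Gamma_0$ with $\gamma\Sigma\cap(\Sigma\cup D^+)=\emptyset$ for all $\gamma\in\Gamma\setminus\Gamma_0$. Put $\cL=\Gamma\cC$. Its lines are disjoint. Each is joined to each of its guards by a perpendicular which crosses no line of $\cL$. Thus if $\ell$ bounds a complementary component $F$, then so does every guard of $\ell$ on the side of $F$, and $F$ lies to the left of that guard.

To prove (a), note that $Y_\tau$ meets both components of $S_0$, so every line has guards on both sides. Hence in $\hM/\Gamma$ both sides of the curve of type $-$ lie in the same complementary component as the left side of the curve of type $+$. The same holds with $+$ and $-$ exchanged. Each side of the curve of type $0$, if there is one, lies in the same component as the left side of one of these curves. So there is only one component.

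For (b), fix $F$. For each boundary line $\ell$ let $I(\ell)$ be the closed interval of $S_\infty$ cut off by $\ell$ on the side away from $F$. These intervals are pairwise disjoint. A point $\xi\in Y(\ell)$ either lies in $I(\ell)$, or lies in some $gJ_i$ on the side of $F$, where $\ell=g\ell_0$. In the second case the guard $\ell''=gb_i\ell_0$ bounds $F$, and
\[
\xi\in gb_iO_i\subset I(\ell'')\cap X(\ell'').
\]
Now suppose that $\xi\in Y(\ell)\cap Y(\ell')$. If the first case holds for both lines, then $\ell=\ell'$. If it holds only for $\ell$, then $\ell$ is the guard occurring for $\ell'$, and we get the contradiction $\xi\in X(\ell)$. If the second case holds for both, with data $(g,i)$ and $(g',i')$, then the two guards coincide, and so $gb_i=g'b_{i'}c^j$ for some $j$. Thus $c^jO_i$ meets $O_{i'}$. By (i) we have $j=0$ and $i=i'$, so $g=g'$ and again $\ell=\ell'$.

For (c), let $F_*$ be the component containing $D^+$, and let $\ell$ be a boundary line. Consider the union of the closed half-planes behind $\ell$ and behind its guards on the side of $F_*$, together with the perpendiculars from $\ell$ to those guards. This set misses $D^+$, and its closure contains $Y(\ell)$. Any two of its points are joined within it by at most five geodesic segments. So the convex hull of $Y(\ell)$ lies within a universal distance $\rho$ of it. Take $D^+$ to have radius $2R+\rho+1$, and let $D$ be the concentric ball of radius $R$.
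\end{proof}

\begin{definition}[Blocks and sheets]
The \emph{block} of a given shape is the compact connected surface obtained by cutting $\hM/\Gamma$ along the image of $\cL$. It has one boundary circle $(\tau,s)$ for each type $\tau$ and each \emph{side} $s=\pm1$, where $s=1$ means that the block lies to the left of the curve. A \emph{sheet} of \emph{level} $n$ is a translate $gF$, with $\psi(g)=n$, of a component $F$ of $\hM\setminus\bigcup\cL$. This means the region bounded by the lines $g\ell$, each of which keeps the type and side of $\ell$.
\end{definition}

Property (b) is $G$-invariant, so it holds for all sheets. The closure of a sheet is the convex hull of its boundary lines.

\begin{fact}\label{unique}
Fix a shape, a level $n$, a boundary circle $(\tau,s)$ and a line $\ell$ of level $n+n_\tau$. Exactly one sheet of this shape and level has $\ell$ as a boundary line of type $\tau$ and side $s$. The stabilizer of a sheet in $G$ is a copy of the fundamental group of its block.
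\end{fact}

\begin{proof}
We may assume that $n=0$. Existence holds because $\Pi$ is transitive on the lines of a level. Let $\Gamma_F$ be the stabilizer in $\Gamma$ of a component $F$. The boundary lines of $F$ of a given type and side form one $\Gamma_F$-orbit, and $\Gamma_F$ contains their stabilizers. So if $\gamma\in\Pi$, and $F$ and $\gamma F$ share such a line, then $\gamma\in\Gamma_F$. This proves both assertions.
\end{proof}

\section{Trees of sheets}\label{treesec}

We now encode a matrix $A\in GL_d(\Z)$, $d\ge2$, by a periodic pattern of blocks. It helps to picture $d$ vertical strands, each a stack of blocks carrying one vector of a basis. To add one vector to another, the middle curve of a long block on the first strand is attached where two blocks of the second strand meet.

\subsection{The gluing pattern}

An \emph{elementary move} on a basis $(v_1,\dots,v_d)$ of $\Z^d$ replaces one entry $v_i$ by $\epsilon v_i+\epsilon'v_j$, where $j\ne i$ and $\epsilon,\epsilon'=\pm1$. We call $i$ the target and $j$ the source. These moves include the transvections, and two of them suffice to change the sign of an entry. So some sequence of $q\ge1$ moves takes the standard basis $(e_i)$ to $(Ae_i)$. Repeat this sequence periodically in both directions. This gives bases $(v_i^u)$ for $u\in\Z$, where move $u$ takes $(v_i^u)$ to $(v_i^{u+1})$, and $v_i^{u+q}=Av_i^u$. Put $k=2qm$.

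For move $u$, with source $j$, place on strand $j$ a long block of level $2um$ with \emph{label} $v_j^u$. On each other strand $i$ place two short blocks, of levels $2um$ and $(2u+1)m$, with labels $v_i^u$ and $v_i^{u+1}$. Write $v(\beta)$ for the label of a block $\beta$.

Suppose that $\beta_+$ is followed by $\beta_-$ on a strand. The curve of type $+$ in $\beta_+$ and the curve of type $-$ in $\beta_-$ have the same level. On the target strand, in the middle of a move, we have
\[
v(\beta_-)=\epsilon v(\beta_+)+\epsilon'v(\beta_0),
\]
where $\beta_0$ is the long block of the move, whose curve of type $0$ also has this level. For each $s=\pm1$ we group together the boundary circles
\[
(-,s)\text{ of }\beta_-,\qquad (+,-\epsilon s)\text{ of }\beta_+,\qquad (0,-\epsilon's)\text{ of }\beta_0,
\]
and call this group a \emph{seam}. At every other meeting $v(\beta_-)=v(\beta_+)$, and we form two seams in the same way, with $\epsilon=1$ and with $\beta_0$ omitted.

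Each boundary circle of each block belongs to exactly one seam. The circles in a seam have the same level and distinct types. They satisfy
\begin{equation}\label{balance}
\sum(\text{side})\cdot(\text{label})=0 .
\end{equation}

\subsection{The tree}

We lift this pattern to a bipartite graph. A vertex of the first kind is a block $\beta$ of the pattern together with a sheet $F$ of the shape and level of $\beta$. We denote it simply by $F$, and put $v(F)=v(\beta)$. A vertex of the second kind, called a \emph{junction}, is a seam together with a line of the level of that seam. Each boundary line $\ell$ of $F$ gives one edge, from $F$ to the junction formed by $\ell$ and the seam containing the corresponding circle of $\beta$.

By Fact~\ref{unique}, a junction has exactly one edge for each circle in its seam. The group $G_k$ acts on the graph with finite quotient, and
\begin{equation}\label{labels}
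v(gF)=A^{\psi(g)/k}v(F)\qquad(g\in G_k).
\end{equation}
We write $X(F,\ell)$ and $Y(F,\ell)$ to indicate that $\ell$ has the type it carries in $F$.

\begin{lemma}\label{tree}
Let $\cT$ be a component of this graph, and let $H$ be its stabilizer in $G_k$.
\begin{enumerate}
\item $\cT$ is a tree. If $F\ne F'$ are sheets of $\cT$, then $F$ has a boundary line $\ell$ such that $F'$ lies in the convex hull of $Y(F,\ell)$.
\item $H$ is finitely generated and quasiconvex in $G$. Also $\psi(H)=k\Z$, and $H\cap\Pi$ has infinite index in $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a path without backtracking through sheets $F_0,F_1,F_2,\dots$, and let $\ell_n$ be the line of the junction between $F_{n-1}$ and $F_n$. Then $\ell_n\ne\ell_{n+1}$, and $\ell_n$ has different types in $F_{n-1}$ and $F_n$. Proposition~\ref{block}(b) and the disjointness of the $X_\tau$ give
\begin{equation}\label{nest}
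Y(F_n,\ell_{n+1})\subset X(F_n,\ell_n)\subset Y(F_{n-1},\ell_n).
\end{equation}
The second inclusion is strict, because the ends of $\ell_n$ lie only in the larger set. So the path cannot close up. For the same reasons, the ends of all boundary lines of $F_n$ lie in $Y(F_{n-1},\ell_n)\subset Y(F_0,\ell_1)$. This proves (a).

The group $H$ acts on $\cT$ with finite quotient and finitely generated vertex stabilizers, so it is finitely generated. Following a strand through one period leads from a sheet to a translate of it by an element with $\psi=k$. This element lies in $H$, so $\psi(H)=k\Z$.

Fix a junction, with line $\ell=g\ell_0$. By Proposition~\ref{block}(b) and \eqref{nest}, the ends of all other lines of $\cT$ lie in $g(X_-\cup X_0\cup X_+)$. So the ends of the lines of $\cT$ form an $H$-invariant set which is not dense in $S_\infty$. On the other hand, a nontrivial normal subgroup of a finite index subgroup of $\Pi$ has limit set $S_\infty$, and hence all its orbits there are dense. Thus $H$ contains no such subgroup. It follows that $H\cap\Pi$ has infinite index in $\Pi$. Since $H\cap\Pi$ is infinite, it also follows that $H$ is not a virtual fiber group. By Fact~\ref{groups}(b), $H$ is quasiconvex.
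\end{proof}

\section{The virtual homological spectrum}\label{specsec}

Equation \eqref{balance} says that the labelled blocks form a two-cycle with twisted coefficients. A nonzero class of this kind in a cover of $N$ is the same as an eigenvector of the monodromy. So it remains to see that the cycle survives in a finite cover.

\begin{theorem}\label{spectrum}
Let $\mu$ be an algebraic unit which is not a root of unity. There are a $k\geq1$, a finite cover $M'\to M$ and a lift $\phi'$ of $\phi^k$ to $M'$ such that $\mu$ is an eigenvalue of $\phi'_*$ on $H_1(M';\C)$.
\end{theorem}

\begin{proof}
Let $A\in GL_d(\Z)$ be the companion matrix of $\mu$, and note that $d\ge2$. Let $\omega:\Z^d\to\C$ be a nonzero homomorphism with $\omega A=\mu\omega$. Build the graph of \S\ref{treesec} for $A$, using any $R$. Choose a component $\cT$ containing a sheet with $\omega(v(F))\ne0$, and let $H$ be its stabilizer. Let $\C_\mu$ be the coefficient system on which $g\in G_k$ acts by $\mu^{\psi(g)/k}$.

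Since $\cT$ is a tree, $H$ is the fundamental group of the quotient graph of groups. By Fact~\ref{unique}, this is the fundamental group of the compact two-complex $Z$ obtained by gluing, along their seams, the blocks in one period of $\cT$. The complex $Z$ is aspherical, since the blocks are aspherical and their boundary circles are $\pi_1$-injective. By \eqref{balance} and \eqref{labels}, the blocks with coefficients $\omega(v(\beta))$ form a nonzero twisted two-cycle. There are no three-cells, so $H_2(H;\C_\mu)\neq0$. (The opposite convention for twisted chains replaces $\mu$ by $\mu^{-1}$, which does not affect what follows.)

The cover of $N$ with group $H$ has a compact core $W$, that is, a compact three-dimensional submanifold whose inclusion is a homotopy equivalence \cite{scott73}. By separability, $W$ embeds in a finite cover $N'$ whose group $G'$ satisfies $H<G'<G_k$ \cite{scott78}.

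We claim that $\psi$ is nonzero on the fundamental group of each component of $\partial W$. Otherwise that component lifts to a closed boundary component of the infinite cyclic cover $\tilde W$. As $\tilde W$ is connected and noncompact, the lift is nonzero in $H_2(\tilde W;\Z)=H_2(H\cap\Pi;\Z)$. But $H\cap\Pi$ has infinite index in a surface group, so it is free. This proves the claim.

Each component $V$ of the closure of $N'\setminus W$ thus contains a loop with $\psi\ne0$. Since $\mu$ is not a root of unity, $H^0(V;\C_\mu)=0$. Excision and duality give $H_3(N',W;\C_\mu)=0$, and so $H_2(W;\C_\mu)$ injects into $H_2(N';\C_\mu)$. The latter group is therefore nonzero.

Since $\psi(G')=k\Z$, the manifold $N'$ is the mapping torus of a lift $\phi'$ of $\phi^k$ to $M'=\hM/(G'\cap\Pi)$. The map $\phi'$ acts trivially on $H_2(M';\C)$ and $\mu\neq1$, so the Wang sequence shows that $\mu$ or $\mu^{-1}$ is an eigenvalue of $\phi'_*$ on $H_1(M';\C)$. As $\phi'_*$ is symplectic, both are.
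\end{proof}

\begin{remark}
The power cannot be omitted, since the homological eigenvalues of a lift of $\phi^k$ have modulus at most $\lambda^k$.
\end{remark}

\section{Semiconjugacies}\label{semisec}

From now on $A$ is hyperbolic. Theorem~\ref{spectrum} and Franks' theorem already produce semiconjugacies to tori. To separate points we need to know their values, and so we construct them directly from the sheets.

\subsection{Indicator functions}

The transverse measures of $\phi$ define a singular flat metric on $\hM$ which is CAT(0). Elements of $G$ are locally affine and take flat geodesics to flat geodesics. A lift $t$ of $\phi$ is $\lambda$-Lipschitz in this metric. For $x\ne y$ the flat distance between $t^nx$ and $t^ny$ is unbounded as $n$ ranges over $\Z$.

Choose a flat axis of $c$, and represent the line $g\ell_0$ by the $g$-image of this axis. By the Morse lemma there is a $\delta$ such that every flat representative lies within $\delta$ of its line. Let $\chi_\ell$ be the indicator function of the closed region to the left of the flat representative of $\ell$. For a sheet $F$ define
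\[
\one_F=1-\sum_{F\text{ left of }\ell}(1-\chi_\ell)-\sum_{F\text{ right of }\ell}\chi_\ell ,
\]
where the sums run over the boundary lines of $F$ and are locally finite. At distance more than $\delta$ from the boundary, $\one_F$ is the indicator function of $F$. Its advantage is exact equivariance: $\one_{gF}(gx)=\one_F(x)$ for all $g\in G$.

By equivariance and compactness there are bounds, independent of $x$ and $n$, for two quantities. The first is the sum of $|\one_F(x)|$ over all sheet vertices of level $n$. The second is the number of junctions of level $n$ whose flat lines pass through $x$.

We now apply Proposition~\ref{block} with $R$ larger than both $\delta$ and the diameter of $M$. Regard the sheet $F_*$ for the long shape as a vertex belonging to the long block of level $0$. Let $v_*$ be its label and $D$ its ball. Let $\cT$ be its component and $H$ the stabilizer of $\cT$. Then $\Pi D=\hM$. By Proposition~\ref{block}(c) and Lemma~\ref{tree}(a),
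\begin{equation}\label{private}
\one_{F_*}=1\text{ on }D,\qquad \one_F=0\text{ on }D\text{ for every other sheet }F\text{ of }\cT .
\end{equation}

\subsection{The series}

Let $P^u$ and $P^s$ be the projections of $\R^d$ onto the unstable and stable subspaces of $A$. For any subgroup $G'$ with $H<G'<G_k$, define $h:\hM\to\T^d$ by
\begin{equation}\label{series}
h(x)=\sum_{\operatorname{level}F\le0}\one_F(x)P^uv(F)-\sum_{\operatorname{level}F>0}\one_F(x)P^sv(F)\pmod{\Z^d},
\end{equation}
where $F$ runs over the sheet vertices of $G'\cT$. By \eqref{labels} the coefficients decay exponentially in $|\operatorname{level}F|$. So for some $\theta<1$ the terms with $|\operatorname{level}F|>L$ contribute $O(\theta^L)$. This estimate is uniform in $x$ and, what is more important, in $G'$.

\begin{lemma}\label{semiconj}
The map $h$ is continuous, and $h(gx)=A^{\psi(g)/k}h(x)$ for all $g\in G'$.
\end{lemma}

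\begin{proof}
Let $h_L$ be the sum of the terms with $|\operatorname{level}F|\le L$, where $L>2m$. Near a point $x_0$ it equals a constant plus a finite sum of terms $\chi_\ell w_J$, one for each junction $J$ of $G'\cT$ whose flat line $\ell$ contains $x_0$. Here $w_J$ is the sum of side times coefficient over the sheets at $J$ which occur in $h_L$.

Suppose that all the sheets at $J$ occur. Let $w\in\Z^d$ be the sum of side times label over those of level at most $0$. By \eqref{balance} the corresponding sum over the others is $-w$. So $w_J=P^uw+P^sw=w$, and this term vanishes in $\T^d$. If some but not all of the sheets at $J$ occur, then the level of $J$ is within $2m$ of $\pm L$, and $w_J=O(\theta^L)$. The number of such junctions through $x_0$ is bounded. Thus the oscillation of $h$ at $x_0$ is $O(\theta^L)$ for every $L$, which proves continuity.

By \eqref{labels}, $h(gx)$ is $A^{\psi(g)/k}$ applied to the series \eqref{series} with the dividing level $0$ replaced by $-\psi(g)$. Moving a sheet from one sum to the other changes the total by $\pm\one_F(x)v(F)$, which lies in $\Z^d$.
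\end{proof}

The next lemma makes precise the sense in which $h$ locates points.

\begin{lemma}\label{locate}
There are constants $\varepsilon,L'>0$, a compact set $Q\subset\hM$ and a finite set $E_0\subset G\setminus H$ such that the following hold whenever $G'\cap E_0=\emptyset$.
\begin{enumerate}
\item If $x\in D$, then $\dist(h(x),0)>\varepsilon$.
\item If $\dist(h(z),0)>\varepsilon$, then $z\in\gamma Q$ for some $\gamma\in G'$ with $|\psi(\gamma)|\le L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Neither the stable nor the unstable subspace of $A$ contains a nonzero integer vector, and so $P^uv_*\notin\Z^d$. Let $3\varepsilon$ be its distance from $\Z^d$. Choose $L$ so that, for every $G'$, the terms of \eqref{series} with $|\operatorname{level}F|>L$ contribute less than $\varepsilon$.

Let $F_1,\dots,F_a$ represent the $H$-orbits of sheets of $\cT$. Choose a compact $Q$ whose translates under the stabilizer of $F_i$ cover the support of $\one_{F_i}$, for each $i$. Suppose that $F$ is a sheet of $G'\cT$ with $|\operatorname{level}F|\le L$ and $\one_F(z)\ne0$. Then $F=\gamma F_i$ for some $i$ and some $\gamma\in G'$ with $z\in\gamma Q$. Here $|\psi(\gamma)|\le L'$ for a constant $L'$ independent of $G'$. This proves (b).

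Let $E_0$ be the set of $\gamma\in G\setminus H$ with $|\psi(\gamma)|\le L'$ and $\gamma Q\cap D\ne\emptyset$. It is finite, because $\Pi$ acts properly. If $G'$ misses $E_0$ and $z\in D$, then the element $\gamma$ above lies in $H$. So $F$ belongs to $\cT$, and $F=F_*$ by \eqref{private}. Hence $h(z)$ is within $\varepsilon$ of $P^uv_*$, proving (a).
\end{proof}

\section{Finite quotients and intersections of cosets}\label{quotsec}

Lemma~\ref{locate} only places a point near a coset of $H$. We will use several cosets whose intersection in $G$ is at most one element, and we need the same to be true in a finite quotient. The Wilson--Zalesskii property \cite{minasyan} is a statement of this kind in the profinite completion. Here it is needed exactly, in a single finite quotient, and for this we use Dehn filling.

We recall what is required. Let $\Lambda$ be a virtually special word hyperbolic group, and let $H$ be an infinite quasiconvex subgroup of infinite index. The commensurators of the minimal infinite intersections of conjugates of $H$ give, up to conjugacy, a finite almost malnormal family $\cP$ of quasiconvex subgroups. This is the peripheral structure induced by $H$ in \cite[Appendix]{agol}. If a conjugate of $H$ meets $P\in\cP$ in an infinite subgroup, then this subgroup has finite index in $P$. Up to conjugacy in $P$ there are finitely many such subgroups.

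The \emph{cusped space} of $(\Lambda,\cP)$ is a Gromov hyperbolic graph obtained by attaching horoballs to a Cayley graph along the cosets of the members of $\cP$ \cite{gm08}. The \emph{depth} of a point is its distance from the Cayley graph. A \emph{filling} is a choice of finite index normal subgroups $N_P\lhd P$, and its \emph{kernel} $K$ is their normal closure in $\Lambda$. A statement holds for \emph{deep} fillings if it holds whenever the $N_P$ lie in certain fixed finite index subgroups of the $P$. Since $\Lambda$ is residually finite, results about sufficiently long $H$-fillings apply to deep fillings.

\begin{fact}\label{filling}
With this notation the following hold.
\begin{enumerate}
\item For deep fillings, $\Lambda/K$ is word hyperbolic and virtually special \cite{wise,agm16}. The image of $H$ is quasiconvex and has smaller height than $H$ \cite[Appendix]{agol}.
\item For deep fillings, $K\cap P=N_P$ \cite{osin}. Also $N_P$ lies in every conjugate of $H$ which meets $P$ in an infinite subgroup, by the finiteness noted above.
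\item Given $C$, deep fillings have the following property \cite[Theorem 6.7]{gm}. If $x\ne y$ are elements of one coset of $K$, then a geodesic from $x$ to $y$ in the cusped space reaches depth $C$ in some horoball, and some $\kappa\in K$ stabilizing that horoball satisfies $d(x,\kappa y)<d(x,y)$.
\item For each quasiconvex $H'<\Lambda$ there is a $C'$ with the following property \cite[Proposition A.6]{mmp}. If a geodesic between two elements of $H'$ reaches depth $C'$ in a horoball, then $H'$ meets the stabilizer of that horoball in an infinite subgroup.
\end{enumerate}
\end{fact}

\begin{proposition}\label{exact}
Let $\Lambda$ be a virtually special word hyperbolic group, $H$ a quasiconvex subgroup, and $\Lambda_0$ a finite index normal subgroup. Let $\cC$ be a finite family of sets of the form $aHb$ with $a,b\in\Lambda$. Then there is a finite index normal subgroup $\Lambda_1$ of $\Lambda$, contained in $\Lambda_0$, such that
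\begin{equation}\label{exacteq}
C_1\Lambda_1\cap\dots\cap C_r\Lambda_1=(C_1\cap\dots\cap C_r)\Lambda_1
\end{equation}
for all $r$ and all $C_1,\dots,C_r\in\cC$.
\end{proposition}

\begin{proof}
The proof is by induction on the height of $H$. If $H$ is finite, choose $\Lambda_1<\Lambda_0$ so that the finite set $\bigcup\cC$ injects into $\Lambda/\Lambda_1$. If $H$ has finite index, choose $\Lambda_1<\Lambda_0\cap H$. In the remaining case, take a deep filling with all $N_P<\Lambda_0$. It suffices to prove \eqref{exacteq} with its kernel $K$ in place of $\Lambda_1$. Indeed, by Fact~\ref{filling}(a) we may then apply the inductive hypothesis to the images of $H$, $\Lambda_0$ and $\cC$ in $\Lambda/K$, and pull back the resulting subgroup.

A nonempty intersection of members of $\cC$ is a coset $H_1a_1$, where $H_1$ is a finite intersection of conjugates of $H$ and is therefore quasiconvex. There are finitely many such cosets. By induction on $r$, it is enough to show for any two of them that
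\[
H_1a_1K\cap H_2a_2K=(H_1a_1\cap H_2a_2)K .
\]
Fix a coset of $K$ which meets both $H_1a_1$ and $H_2a_2$. In it choose $x_1\in H_1a_1$ and $x_2\in H_2a_2$ at the least possible distance in the cusped space. We show that $x_1=x_2$.

If not, Fact~\ref{filling}(c) gives a horoball and an element $\kappa$. Consider the geodesic pentagon with vertices
\[
1,\quad x_1a_1^{-1},\quad x_1,\quad x_2,\quad x_2a_2^{-1}.
\]
The two sides from $x_ia_i^{-1}$ to $x_i$ have lengths independent of the filling, and so they stay at bounded depth. Geodesic pentagons are uniformly slim. So if $C$ was chosen large enough, then for $i=1$ or $i=2$ the side from $1$ to $x_ia_i^{-1}$ reaches the depth required by Fact~\ref{filling}(d) in the same horoball. Thus $H_i$ meets the stabilizer of the horoball in an infinite subgroup. Applying Fact~\ref{filling}(b) to each conjugate of $H$ used to define $H_i$ gives $\kappa\in H_i$. If $i=2$ replace $x_2$ by $\kappa x_2$, and if $i=1$ replace $x_1$ by $\kappa^{-1}x_1$. The new pair is closer together, a contradiction.
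\end{proof}

\section{Putting it all together}\label{allsec}

We use all the $G$-translates of the map $h$ at once. Two points with the same image are then near the same translates of $\cT$. In a well chosen cover this forces them to be a bounded distance apart, and expansiveness does the rest.

\subsection{The embedding theorem}

\begin{theorem}\label{embed}
Let $\phi$ be an orientation-preserving \pA\ map of a closed oriented surface $M$, and let $A\in GL_d(\Z)$ be hyperbolic. There are a finite regular cover $M'\to M$, a lift $\phi':M'\to M'$ of $\phi$, a hyperbolic automorphism $B$ of a torus $(\T^d)^n$, and a topological embedding $\bh:M'\to(\T^d)^n$ with
\[
\bh\circ\phi'=B\circ\bh .
\]
Some positive power of $B$ is the product of $n$ copies of a positive power of $A$.
\end{theorem}

\begin{proof}
We keep the notation of \S\ref{semisec}, and begin by fixing some data which do not depend on the cover. Let $r$ be one more than the height of $H$, which is finite by Lemma~\ref{tree}(b) and Fact~\ref{groups}(c). Define finite sets
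\begin{align*}
E_1&=\{g\in G: 1\le\psi(g)\le r,\ gD\cap D\ne\emptyset\},\\
E_2&=\{e\in G: |\psi(e)|\le L'+r,\ eD\cap Q\ne\emptyset\}.
\end{align*}
Suppose that $g_1,\dots,g_r\in E_1$ represent distinct cosets $g_iH$. Then $\bigcap g_iHg_i^{-1}$ is finite, and hence trivial. So for any $e_1,\dots,e_r\in E_2$ the set $\bigcap g_iHe_i$ has at most one element. Let $E_3$ be the finite set consisting of $1$ and all elements which arise in this way. Let $R'$ bound the flat diameters of the sets $D\cup eD$ for $e\in E_3$.

By separability and residual finiteness there is a finite index normal subgroup $G_0$ of $G$ such that:
\begin{itemize}
\item[(i)] $\psi(G_0)\subset k'\Z$, where $k'$ is a multiple of $k$ which exceeds $|\psi(e)|$ for all $e\in E_3$;
\item[(ii)] $G_0H\cap E_0=\emptyset$;
\item[(iii)] each nontrivial element of $G_0\cap\Pi$ moves every point a flat distance greater than $(\lambda+1)R'$.
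\end{itemize}
Let $G_1<G_0$ be given by Proposition~\ref{exact} for the sets $gHe$ with $g\in E_1$ and $e\in E_2$. Put $\Pi_1=G_1\cap\Pi$ and $M'=\hM/\Pi_1$. Since $\Pi_1$ is normal in $G$, a lift $t\in G$ of $\phi$ induces a lift $\phi'$ on $M'$. Let $h$ be the map \eqref{series} for $G'=G_1H$.

The target torus is
\[
T=\{f:G\to\T^d\ :\ f(g\gamma)=A^{-\psi(\gamma)/k}f(g)\text{ for all }g\in G,\ \gamma\in G'\}.
\]
Evaluation at coset representatives identifies $T$ with $(\T^d)^n$, where $n=[G:G']$. The group $G$ acts on $T$ by the automorphisms $(af)(g)=f(a^{-1}g)$. Since $G_1$ is normal, an element $\gamma\in G_1$ acts as $A^{\psi(\gamma)/k}$ on every factor. So $\Pi_1$ acts trivially. The automorphism $B$ induced by $t$ has a power of the required form, and in particular it is hyperbolic.

Define $\bh:\hM\to T$ by $\bh(x)(g)=h(g^{-1}x)$. By Lemma~\ref{semiconj} this is well defined, continuous and $G$-equivariant. It therefore descends to $M'$, where it satisfies $\bh\phi'=B\bh$. Since $M'$ is compact, it remains to prove injectivity.

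We claim that if $\bh(x)=\bh(y)$ for $x,y\in\hM$, then $x$ is within flat distance $R'$ of the orbit $\Pi_1y$. By equivariance under $\Pi$ we may assume that $x\in D$. Write $y\in y_0D$ with $y_0\in\Pi$. For $i=1,\dots,r$ the $\Pi$-translates of $t^iD$ cover $\hM$, so there is a $g_i\in E_1$ with $\psi(g_i)=i$ and $x\in g_iD$.

The cosets $g_iH$ are distinct. Indeed, suppose that $\gamma=g_i^{-1}g_j\in H$ with $i\ne j$. Then $\gamma F_*$ is a sheet of $\cT$ of nonzero level, and
\[
\one_{\gamma F_*}(g_i^{-1}x)=\one_{F_*}(g_j^{-1}x)=1 .
\]
As $g_i^{-1}x\in D$, this contradicts \eqref{private}.

Now $h(g_i^{-1}y)=h(g_i^{-1}x)$, and by Lemma~\ref{locate}(a) this point is more than $\varepsilon$ from $0$. By Lemma~\ref{locate}(b), $g_i^{-1}y\in\gamma_iQ$ for some $\gamma_i\in G'$ with $|\psi(\gamma_i)|\le L'$. Hence $e_i=\gamma_i^{-1}g_i^{-1}y_0$ lies in $E_2$, and $y_0\in g_iG'e_i=g_iHe_iG_1$. This holds for every $i$, so \eqref{exacteq} gives
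\[
y_0\in\Big(\bigcap_{i=1}^r g_iHe_i\Big)G_1\subset G_1E_3 .
\]
Write $y_0=\gamma e$ with $\gamma\in G_1$ and $e\in E_3$. Since $\psi(y_0)=0$, condition (i) forces $\psi(\gamma)=0$, that is, $\gamma\in\Pi_1$. Then $\gamma^{-1}y\in eD$ and $x\in D$, which proves the claim.

Finally, suppose that $\bh(x)=\bh(y)$. Then $\bh(t^jx)=\bh(t^jy)$ for all $j\in\Z$. By the claim and the normality of $\Pi_1$, there are $\delta_j\in\Pi_1$ such that $t^j\delta_jy$ is within flat distance $R'$ of $t^jx$. Since $t$ is $\lambda$-Lipschitz, the points $t^{j+1}\delta_jy$ and $t^{j+1}\delta_{j+1}y$ are within $(\lambda+1)R'$ of each other. They lie in one $\Pi_1$-orbit, so $\delta_j=\delta_{j+1}$ by (iii). Thus the full $t$-orbits of $x$ and $\delta_0y$ stay a bounded flat distance apart, and so $x=\delta_0y$. Hence $\bh$ is injective on $M'$.
\end{proof}

\begin{corollary}\label{factor}
For every hyperbolic $A\in GL_2(\Z)$, some power of $\phi$ lifts to a map of a finite cover of $M$ which is semiconjugate to $A$ by a continuous surjection onto $\T^2$.
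\end{corollary}

\begin{proof}
In the proof above $\psi(G')=k\Z$. So $h$ descends to $\hM/(G'\cap\Pi)$, where it semiconjugates a lift of $\phi^k$ to $A$. It is not constant, since $\bh$ is injective. Its image is therefore a closed invariant set containing a nonconstant path. The forward or the backward iterates of this path come arbitrarily close to all points of arbitrarily long segments in an eigendirection of $A$. That direction has irrational slope, so the image is $\T^2$.
\end{proof}

\subsection{Example}

Let $\phi$ be a \pA\ map which acts trivially on $H_1(M;\Z)$; such maps were constructed by Thurston \cite{thurston}. Suppose that $f$ semiconjugates $\phi$ into a hyperbolic toral automorphism $B$. The image of $f_*$ on first homology is fixed by $B$, and so it is zero. Thus $f$ lifts to a map into Euclidean space, whose image is compact and invariant under a hyperbolic affine map. So $f$ is constant. This shows that the cover in Theorem~\ref{embed} cannot be omitted.

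Now let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ be the cat map. It is carried out by the two moves
\[
(e_1,e_2)\ \longmapsto\ (e_1,\,e_1+e_2)\ \longmapsto\ (2e_1+e_2,\,e_1+e_2).
\]
So $k=4m$, and the complex $Z$ consists of two long blocks and four short ones, with four seams along which three blocks meet. By Corollary~\ref{factor}, a lift of $\phi^{4m}$ has the cat map as a factor. By Theorem~\ref{embed}, a lift of $\phi$ embeds in a toral automorphism which has a power in common with a product of cat maps. The proofs give no explicit bound on the degrees of these covers or on the number of factors.

\end{document}
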